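\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\rcal}{\mathcal{R}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\NN}{\mathsf N}
\newcommand{\XX}{\mathsf X}
\newcommand{\PP}{\mathsf P}
\newcommand{\ep}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{defn}[theo]{{\sc Definition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Spectral gap and uniformly good curves]{A spectral gap for Fourier integral operators and uniformly good curves}
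\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform spectral gap for quantizations of nonlinear area preserving maps. It needs no arithmetic hypothesis and is stable under perturbation of the maps. In particular, every dense group of Hamiltonian diffeomorphisms of a closed surface contains finitely many elements whose quantizations have no common approximate eigenvector. We use the gap to exclude cancellation in restrictions of individual Laplace eigenfunctions. If a curve $H$ on a negatively curved surface has one stable periodic billiard trajectory, then $\|\phi_\lambda\|_{L^2(H)}\ge c\|\phi_\lambda\|_{L^2(M)}$ for \emph{all} eigenfunctions of large frequency, and likewise for the Neumann data. This covers an open and dense set of closed curves.
\end{abstract}

\maketitle

The subject of this article is the size of the restriction of a Laplace eigenfunction to a fixed curve. Let $(M,g)$ be a closed, connected, oriented $C^\infty$ surface, and let
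$$-\Delta\phi_\lambda=\lambda^2\phi_\lambda,\qquad \|\phi_\lambda\|_{L^2(M)}=1 .$$
A \emph{curve} $H\subset M$ is a compact immersed $C^\infty$ one-manifold, possibly disconnected or with boundary. Toth and Zelditch \cite{TZ} showed that, in the analytic category, the `goodness' bound $\|\phi_\lambda\|_{L^2(H)}\ge e^{-C\lambda}$ implies that $\phi_\lambda$ has $O(\lambda)$ zeros on a connected closed curve $H$. Under an asymmetry condition and a flowout condition, they proved $\|\phi_\lambda\|_{L^2(H)}\ge C_\delta$ along a subsequence of density $1-\delta$. We are interested in bounds with no exceptional subsequence.

\begin{defn}
A curve $H$ is \emph{uniformly good} if there are $c,\lambda_0>0$ such that every normalized eigenfunction with $\lambda\ge\lambda_0$ satisfies both
$$\|\phi_\lambda\|_{L^2(H)}\ge c\qquad\text{and}\qquad\|\lambda^{-1}\partial_\nu\phi_\lambda\|_{L^2(H)}\ge c .$$
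\end{defn}

Zelditch \cite[Conjecture 4.12]{Ze} conjectured the first bound for asymmetric curves on compact hyperbolic surfaces. The obstacle is interference. Two waves cross $H$ with each tangential momentum, and their traces may cancel. The cross term is a matrix element of a Fourier integral operator, called $F_{T,\epsilon}$ in \cite{TZ}, and the local Weyl law controls it only on average over the spectrum. Complete cancellation would make $\phi_\lambda$ a common approximate eigenvector of many Fourier integral operators. Our main theorem shows that such vectors do not exist when the family of operators is large enough.

\subsection{A spectral gap for quantized canonical transformations}

We use the Weyl calculus $\Op=\Op_h$ on $\R$ and refer to \cite{Zw} for background. Fourier integral operators are of order zero and compactly microlocalized. Their amplitudes are bounded in $C^\infty$ but otherwise depend arbitrarily on $h$, so constant phase factors are free. Let $u=(u_h)$ be a bounded sequence in $L^2(\R)$, $h\to0$, with defect measure $\mu$ on $\R^2=T^*\R$.

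\begin{defn}\label{SYM}
A canonical transformation $\kappa:V\to V'$ between open subsets of $\R^2$ is a \emph{symmetry} of $u$ if each point of $V$ has a neighborhood $V_0$ with the following property. There is a Fourier integral operator $U$ associated to $\kappa$, with principal symbol of modulus one over $V_0$, such that $\|\Op(\chi)(Uu_h-u_h)\|\to0$ for all $\chi\in C_c^\infty(\kappa V_0)$.
\end{defn}

\begin{theo}\label{GAP}
There exist a finite set $\fcal$ of polynomial canonical transformations of $\R^2$, a closed disc $B$, an integer $m$ and $\delta>0$ with the following property. Suppose that for each $\kappa\in\fcal$ the sequence $u$ has a symmetry $\tilde\kappa$, defined near $B$, with
\begin{equation}\label{APPROX}\|\tilde\kappa-\kappa\|_{C^{m+1}(B)}<\delta .\end{equation}
Then $\mu$ vanishes on the unit disc.
\end{theo}

The theorem has a global form. Let $X$ be a compact Riemann surface with a positive Hermitian line bundle $\mathbb L$, whose curvature defines the area form. For each $\kappa\in\operatorname{Ham}(X)$ fix a generating Hamiltonian, and let $U_k(\kappa)$ be its time-one Berezin--Toeplitz propagator on $H^0(X,\mathbb L^k)$.

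\begin{cor}\label{DENSE}
Let $\Gamma$ be any $C^\infty$-dense subgroup of $\operatorname{Ham}(X)$. There are a finite set $S\subset\Gamma$ and $c>0$ such that, for all large $k$ and all unit vectors $u\in H^0(X,\mathbb L^k)$,
$$\min_{\kappa\in S}|\langle U_k(\kappa)u,u\rangle|\le1-c .$$
\end{cor}

\subsection{A dynamical condition for uniform goodness}

A \emph{billiard trajectory} of $H$ is a broken geodesic which is reflected at some of its transversal intersections with the interior of $H$ and passes straight through all its other intersections with $H$. A periodic trajectory is \emph{stable} if its Poincar\'e map is elliptic, has no eigenvalue which is a root of unity of order $\le4$, and has non-zero first Birkhoff coefficient. Having a stable periodic trajectory is an open condition on $(g,H)$.

\begin{theo}\label{STABLE}
Let $(M,g)$ have negative curvature. Every curve with a stable periodic billiard trajectory is uniformly good.
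\end{theo}

\begin{theo}\label{GENERIC}
Let $(M,g)$ have curvature $\le-k_0^2<0$. The uniformly good curves contain a $C^\infty$-open and dense set of closed curves. They also contain an open and dense subset of the arcs, of any length, whose geodesic curvature satisfies $|k_H|<k_0$ at some point.
\end{theo}

Negative curvature is not needed for the existence of such curves.

\begin{theo}\label{ANY}
Let $(M,g)$ be arbitrary and let $\Omega\subset M$ be an open set which every geodesic meets. There is a finite union $H\subset\Omega$ of small closed curves such that $H'$ is uniformly good for $g'$ whenever $(g',H')$ is $C^\infty$-close to $(g,H)$.
\end{theo}

\subsection{Counting nodal points on curves}

A uniformly good curve lies in the nodal set of no eigenfunction with $\lambda\ge\lambda_0$. Thus Theorem \ref{STABLE} excludes persistent nodal curves with no analyticity assumption. If $g$ and the connected closed curve $H$ are real analytic, it also verifies the hypothesis of the theorem of \cite{TZ} quoted above, and gives
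$$\#\{x\in H:\phi_\lambda(x)=0\}\le A_{g,H}\,\lambda\qquad\text{for all }\lambda\ge\lambda_0 .$$

\subsection{Outline of the proof}

Approximate invariance forces certain long products of averaged Fourier integral operators to have norm at least $C^{-n}$, where $n$ is the length (Section \ref{MODEL}). We prove an incompatible upper bound in two steps.

First, a random product spreads every state almost evenly over phase space, down to the Planck scale (Section \ref{SPREAD}). This is a quantum version of the drift inequality for the two-point motion of a random dynamical system \cite{BS}.

Second, a short random product almost equidistributes the $m$-jet of the phase of a Lagrangian state at scale $h^2$ (Section \ref{JETS}). The reason is that a hyperbolic map contracts high derivatives so strongly that the word can be read off from the jet. This replaces a Diophantine condition and survives perturbation. Separation of words by derivatives was used for other purposes by Tsujii \cite{Ts} and by B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}, and the logarithmic time WKB method goes back to Anantharaman \cite{An}. In Section \ref{PROOFGAP} we convert the equidistribution into cancellation, using the classical multilinear Plancherel inequality for the moment curve and a dichotomy in the spirit of Bourgain and Guth \cite{BGu}.

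In Sections \ref{RICHSECT}--\ref{EX} we find the maps \eqref{APPROX} among billiard maps, by rescaling at a tangency of two invariant circles. Flows in the closure of a pseudogroup appear in the work of Nakai \cite{Na}, and universal rescaling limits near generic elliptic points in that of Gelfreich and Turaev \cite{GT}.

\subsection{Related results and open problems}

Bourgain and Rudnick \cite{BR} proved uniform lower bounds for curved arcs on the flat torus. In negative curvature, Dyatlov, Jin and Nonnenmacher \cite{DJN} proved that all defect measures of eigenfunctions have full support, which we use. Galkowski and Zelditch \cite{GZ} deduced a uniform lower bound on any curve for the \emph{sum} of the Dirichlet and Neumann norms, which is insensitive to interference. For Dirichlet data alone there are exponential lower bounds on special curves \cite{J,ET}, and the bound $\lambda^{-\epsilon}$ for Hecke--Maass forms on closed horocycles \cite{GRS}. Wu and Xiao \cite{WX} treat joint eigenfunctions of integrable systems when the two waves do not both occur, and construct non-geodesic persistent nodal curves on tori. The preprint \cite{WZ} asserts a uniform bound for every curve in negative curvature. As stated this is contradicted by odd eigenfunctions on the fixed curve of a reflection, and we do not use it.

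For dense subgroups of $SU(2)$, acting on $X=S^2$, a spectral gap was proved by Bourgain and Gamburd \cite{BG} when the generators have algebraic entries. Removing such hypotheses is the problem of Gamburd, Jakobson and Sarnak \cite{GJS}. Corollary \ref{DENSE} solves its analogue for $\operatorname{Ham}(X)$, but says nothing about $SU(2)$, because the proof uses jets of high order. Spectral gaps for the classical action of random diffeomorphisms on functions are studied in \cite{DD}.

We do not prove Zelditch's conjecture for every asymmetric curve. For instance, our criterion is not available for a small geodesic circle on a hyperbolic surface, although Theorem \ref{GENERIC} covers generic perturbations of it. The extension of Theorem \ref{GAP} to more degrees of freedom is also left open.

\section{\label{MODEL}The model operators}

\subsection{Conventions}

Symmetries are stable under restriction, composition and inversion, and they preserve $\mu$ by Egorov's theorem. Let $\kappa:V\to V'$ be a symmetry and $0\le\chi\in C_c^\infty(V')$. Write $\chi=\sum\chi_j$ with $\chi_j\ge0$ of small support and put $T=\sum\Op(\chi_j)U_j$, with $U_j$ as in Definition \ref{SYM}. Then $T$ is a Fourier integral operator associated to $\kappa$, and
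\begin{equation}\label{GLUE}|\sigma(T)|\le\chi,\qquad Tu=\Op(\chi)u+o(1).\end{equation}

We fix
$$\beta=10^{-3},\qquad m=\beta^{-4},\qquad s=1-\beta^6/2 .$$
An absolute integer $L\ge2$ is chosen in Lemma \ref{LOWER}. Next $\ep$ is chosen small, with $1/\ep\in\Z$, and then $\delta$ is chosen small in terms of $\ep$. Finally $u$ is given and $h\to0$. Through Section \ref{PROOFGAP}, \emph{the letters $C,c$ denote positive constants depending only on $\beta$ and $L$.} Constants in $O(\cdot)$ may also depend on $\ep$ and on the operators constructed below, but not on $h$ or on the length of any product.

\subsection{Gates and letters}

A \emph{gate of type} $i\in\{1,\dots,L\}$ is a triple $G=(\alpha,d,\sigma)$, where $\sigma=\pm1$, $\alpha\in\ep^2\Z\cap[2i,2i+1)$, and $d=(d_5,\dots,d_m)$ has \emph{digits}
$$d_j\in\ep^{j-1}\Z\cap[0,\ep^3).$$
Thus $d_j$ takes $\ep^{4-j}$ values. A \emph{branch} is a number $b\in10\ep\Z\cap[-L,L]$, and a \emph{letter} is a pair $a=(G,b)$. Put
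$$f_a(x)=bx+\frac{\alpha x^2}2+\sum_{j=5}^m\frac{d_jx^j}{j!}.$$
The function $f_a(y)-f_a(x)+\sigma\ep xy$ generates the polynomial canonical transformation $(x,\xi)\mapsto(y,\eta)$ given by
\begin{equation}\label{MAP}\xi=f_a'(x)-\sigma\ep y,\qquad\eta=f_a'(y)+\sigma\ep x .\end{equation}
It gives a quarter turn to a thin strip around the graph of $f_a'$, and changing $\sigma$ inverts it. We let $\fcal$ consist of these maps and of the translations by vectors in $\ep^2\Z^2$ of length $\le20L$. The disc $B$ has center $0$ and radius $20L$.

Assume the hypothesis of Theorem \ref{GAP}. For a letter with $\sigma=1$, the approximating symmetry has, near $[-1,1]^2$, a generating function
$$S_a(y,x)=f_a(y)-f_a(x)+\sigma\ep xy+e_a(y,x).$$
After a cutoff, $e_a\in C_c^\infty(\R^2)$ and $\|e_a\|_{C^{m+2}}\to0$ as $\delta\to0$. Let $\kappa_a$ be the global map generated by $S_a$. Using $(y,x)$ as coordinates on its graph, apply \eqref{GLUE} with a cutoff $0\le\chi_a\le1$ supported in $[-1,1]^2$ and equal to $1$ on $[-\frac12,\frac12]^2$. Up to $O(h)$ in norm we obtain
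$$T_av(y)=\Big(\frac\ep{2\pi h}\Big)^{1/2}\int e^{iS_a(y,x)/h}q_a(y,x)v(x)\,dx,$$
where $q_a$ is supported in $[-1,1]^2$, bounded in $C^\infty$, and $|q_a|\le2$. For $\sigma=-1$ we define $T_a$ as the adjoint of the corresponding operator with $\sigma=1$. It has the same form. Put
$$T_G=\sum_bT_{(G,b)},\qquad P_i=\E\,T_G,$$
where $\E$ is the uniform average over gates of type $i$. Each $P_i$ is self-adjoint. The operator $T_{(G,b)}$ is microlocalized on both sides in the interior of
$$\Pi_b=\{|x|\le2,\ |\xi-\alpha x-b|\le3\ep\}.$$
For fixed $G$ these parallelograms are disjoint, so $\|T_G\|\le2$ for small $h$.

A product $P_{i_n}\cdots P_{i_1}$ is \emph{alternating} if consecutive types are different.

\begin{lem}\label{LOWER}
Let $L$ be a sufficiently large absolute constant, and suppose that $\mu$ does not vanish on the unit disc. Then for small $h$ and every $n$, some alternating product of length $n$ has norm at least $L^{-n}$.
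\end{lem}

\begin{proof}
Let $R=[-3,3]\times[-6L,6L]$, and let $\mu_*>0$ be the largest measure of a disc of radius $\ep^2$ centered in $R\cap\ep^2\Z^2$. Then $\mu(R)\le100L\ep^{-4}\mu_*$. Invariance under the approximate translations shows that every disc of radius $3\ep^2$ in $R$ has measure $\ge\mu_*$. The set $\{\chi_a=1\}$ contains $\{|y|\le\frac12,\ |\eta-\alpha y-b|\le\ep/4\}$, and hence, for small $\ep$, at least $\ep^{-3}/100$ disjoint such discs. There are at least $L/(6\ep)$ branches.

Take $v=\Op(\chi)u$, where $0\le\chi\le1$ is supported in $R$ and equals $1$ on $[-2,2]\times[-5L,5L]$. By \eqref{GLUE}, the self-adjoint contractions $Q_i=P_i/2$ satisfy $\langle Q_iv,v\rangle\ge\theta\|v\|^2>0$, with $\theta\in(0,1)$ an absolute constant independent of $L$. We fix $L>8/\theta^2$.

Suppose that all alternating products of $n$ of the $Q_i$ have norm $\le L^{-n}$. For $0\le z<1$, the sum $W$ of all alternating products of the $zQ_i$, including the empty one, then converges absolutely. Its part $W_i$ with leftmost factor $zQ_i$ satisfies $W_i=zQ_i(W-W_i)$. This gives the familiar identity for free products,
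$$(1-Z(z))W=1,\qquad Z(z)=\sum_izQ_i(1+zQ_i)^{-1}.$$
So $1$ is never in the spectrum of the self-adjoint operator $Z(z)$. Since $Z(0)=0$, continuity gives $Z(z)\le1$. But $t/(1+t)\ge t-2t^2$ for $|t|\le\frac12$, so $\langle Z(\theta/4)v,v\rangle\ge L\theta^2\|v\|^2/8>\|v\|^2$, a contradiction.
\end{proof}

Define $\ell$ by $\ep^\ell=h^2$. The next three sections prove the following.

\begin{prop}\label{UPPER}
There is an integer $n_*\le C\ell$ such that every alternating product of length $n_*$ has norm $O(C^{n_*}h^{\beta^6/8})$.
\end{prop}

If $\ep$ is small enough then $(CL)^{n_*}\le h^{-\beta^6/16}$, and Proposition \ref{UPPER} contradicts the conclusion of Lemma \ref{LOWER} as $h\to0$. Thus it implies Theorem \ref{GAP}.

\section{\label{SPREAD}Spreading of mass in phase space}

On $L^2(\R^2)=L^2(\R)\otimes L^2(\R)$ introduce the relative position and momentum
$$\XX=\frac{x_1-x_2}{\sqrt{2h}},\qquad\PP=\frac{hD_{x_1}-hD_{x_2}}{\sqrt{2h}},\qquad[\XX,\PP]=i,$$
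and the oscillators
$$\NN_{\alpha,\rho}=\rho^2\XX^2+\rho^{-2}(\PP-\alpha\XX)^2\ge1,\qquad\NN=\NN_{0,1}.$$
The \emph{energy} of $v\in L^2(\R)$ is
$$\ecal(v)=\langle\NN^{-s}(v\otimes v),v\otimes v\rangle\le\|v\|^4 .$$
It is of order $1$ for a coherent state and of order $h^s$ for an evenly spread state. We use repeatedly that comparable positive quadratic forms have comparable Weyl quantizations, and that by the L\"owner--Heinz theorem the powers $-s$ of these are comparable too.

\begin{lem}\label{OSC}
For $0<\rho\le1$ we have $\int_0^{2L+1}\NN_{\alpha,\rho}^{-s}\,d\alpha\le C\rho^c\,\NN^{-s}$.
\end{lem}

\begin{proof}
We work in the relative variable alone. The operator $\NN_{\alpha,\rho}$ is comparable to the rotation of $\NN_{0,\rho}$ through the angle $\arctan\alpha$. The average of $\NN_{0,\rho}^{-s}$ over all rotations is diagonal in the Hermite basis $(e_n)$, so it suffices to bound its diagonal entries.

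Let $\mathsf A=(\XX+i\PP)/\sqrt2$ and $F(n)=(n+1)^{-s}$. We write $F$ also for $F(\mathsf A^*\mathsf A)$, which is comparable to $\NN^{-s}$. Put $B_1=\frac12(\mathsf A^2-\mathsf A^{*2})$ and $B_2=\frac i2(\mathsf A^2+\mathsf A^{*2})$. Then $e^{tB_1}$ is the unitary dilation group, and we must show that
$$f(t)=\langle Fe^{tB_1}e_n,e^{tB_1}e_n\rangle\le Ce^{-c|t|}f(0),$$
uniformly in $n$. If $\pi$ is the metaplectic representation, the function $\gamma\mapsto\langle F\pi(\gamma)^{-1}e_n,\pi(\gamma)^{-1}e_n\rangle$ is smooth and bi-invariant under rotations. The radial form of the Casimir operator therefore gives
$$f''+2\coth(2t)f'=\langle(\lcal F)e^{tB_1}e_n,e^{tB_1}e_n\rangle,\qquad\lcal F=\sum_{j=1}^2[B_j,[B_j,F]].$$
The operator $\lcal F$ is diagonal, with entries
$$\lcal F(n)=(n+1)(n+2)\big(F(n+2)-F(n)\big)+n(n-1)\big(F(n-2)-F(n)\big).$$
The last term is absent for $n=0,1$. For the exponent $s=1$ and $n\ge2$ the right side equals $-\frac{2(n+2)}{n+3}+\frac{2n}{n+1}<0$. By concavity of $t^s$, we get $\lcal F(n)<0$ for our $s$ and all $n$. Since $\lcal F(n)/F(n)\to-4s(1-s)$, it follows that $\lcal F\le-cF$.

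Hence $(\sinh(2t)f')'\le-c\sinh(2t)f$ for $t>0$. So the even function $f$ decreases for $t>0$, and integration gives $\sinh(2t)f'(t)\le-cf(t)\sinh^2t$. Thus $f(t)\le(\cosh t)^{-c/2}f(0)$.
\end{proof}

\begin{lem}\label{ONESTEP}
For every gate $G=(\alpha,d,\sigma)$,
$$\ecal(T_Gv)\le C\langle\NN_{\alpha,\ep}^{-s}(v\otimes v),v\otimes v\rangle+O(h^s)\|v\|^4 .$$
\end{lem}

\begin{proof}
Write $T_b=T_{(G,b)}$ and $T_G\otimes T_G=\tcal+\rcal$, where $\tcal=\sum_bT_b\otimes T_b$. The range of $\rcal$ is microlocalized in a compact set away from the diagonal, on which $h\NN$ is elliptic. Hence $\|\NN^{-1}\rcal\|=O(h)$, and so $\|\NN^{-s/2}\rcal\|=O(h^{s/2})$.

For the map \eqref{MAP} we have $\ep x=\sigma(\eta-f_a'(y))$ and
$$\ep^{-1}(\xi-\alpha x-b)=-\sigma y+\ep^{-1}(f_a'(x)-\alpha x-b).$$
Since the digits are at most $\ep^3$, both are functions of $(y,\eta)$ with gradient at most $C$ on the convex set $\Pi_b$. For small $\delta$ the same holds for $\kappa_a$. The difference of either function at two points of $\Pi_b$ is thus $A_1\cdot(y_1-y_2)+A_2\cdot(\eta_1-\eta_2)$, with smooth $A_j$ bounded by $C$. Egorov's theorem now gives, for $\mathsf Y=\ep\XX$ and for $\mathsf Y=\ep^{-1}(\PP-\alpha\XX)$,
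$$\tcal\,\mathsf Y=\XX\,\tcal_1+\PP\,\tcal_2+O(h^{1/2}),\qquad\tcal_j=\sum_b\Op(A_{j,b})(T_b\otimes T_b).$$
The $\Pi_b$ are disjoint, so $\tcal,\tcal_1,\tcal_2$ have norms at most $C$. Taking adjoints, $\|\NN_{\alpha,\ep}^{1/2}\tcal^*F\|\le C\|\NN^{1/2}F\|$. Interpolation with $\|\tcal^*\|\le C$ and duality give $\|\NN^{-s/2}\tcal F\|\le C\|\NN_{\alpha,\ep}^{-s/2}F\|$.
\end{proof}

\begin{prop}\label{FLAT}
There is an integer $n_0\le C\ell$ such that, for independent uniformly distributed gates of any prescribed types and $\|v\|\le1$,
$$\E\,\ecal(T_{G_{n_0}}\cdots T_{G_1}v)=O(C^{n_0}h^s).$$
\end{prop}

\begin{proof}
The operators $\NN_{\alpha,\ep}$ and $\NN_{\alpha',\ep}$ are comparable when $|\alpha-\alpha'|\le\ep^2$. The two lemmas therefore give $\E\,\ecal(T_Gv)\le C\ep^c\ecal(v)+O(h^s)\|v\|^4$. Iterate this $n_0=\lceil\ell/c\rceil$ times, using $\|T_G\|\le2$.
\end{proof}

\section{\label{JETS}Lagrangian states and their jets}

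\subsection{Propagation}

Let $J=[-50L,50L]$. A real $\psi\in C^\infty(J)$ is a \emph{phase of type} $i\in\{0,\dots,L\}$ if $\|\psi'-b-\alpha x\|_{C^m(J)}\le\frac1{10}$ for some $|b|\le10L$ and $\alpha\in[2i,2i+1]$.

Let $a$ be a letter of a different type. Then $|f_a''-\psi''|\ge\frac12$ and $|f_a'(0)-\psi'(0)|\le12L$. For $y\in J$, the function $S_a(y,\cdot)+\psi$ therefore has a unique critical point $X(y)\in J$, given by
$$(f_a'-\psi')(X)=\sigma\ep y+\partial_xe_a(y,X).$$
Denote the critical value by $\Gamma_a\psi(y)$. Then $(\Gamma_a\psi)'=f_a'+\sigma\ep X+\partial_ye_a(y,X)$. For small $\delta$, implicit differentiation gives
\begin{equation}\label{DERIV}
\begin{gathered}
|X'|\ge\ep/C,\qquad|X^{(j)}|\le C\ep^j\quad(j\le m),\\
|(\Gamma_a\psi-f_a)^{(j)}|\le C\ep^j\quad(1\le j\le m+1).
\end{gathered}
\end{equation}
In particular $\Gamma_a\psi$ is a phase of the same type as $a$. By stationary phase \cite[Theorem 7.7.5]{Ho},
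$$T_a(e^{i\psi/h}V)=e^{i\Gamma_a\psi/h}A\cdot V\circ X+O_{L^2}(h\|V\|_{C^4}),$$
where $A$ is supported in $[-1,1]$, $|A|\le C\ep^{1/2}\le\frac12$, and $\|A\|_{C^{m-1}}=O(1)$.

From now on $n=\lceil\beta^2\ell\rceil$, so that for small $\ep$ and $h$
\begin{equation}\label{SHORT}(C/\ep)^n\le h^{-3\beta^2}.\end{equation}
Let $w=(a_1,\dots,a_n)$ be a word with alternating types and let $\psi$ be of type $0$. Put $T_w=T_{a_n}\cdots T_{a_1}$ and $\psi_w=\Gamma_{a_n}\cdots\Gamma_{a_1}\psi$. Iteration gives
\begin{equation}\label{WKB}T_w(e^{i\psi/h}V)=e^{i\psi_w/h}A_w\cdot V\circ X_w+O_{L^2}(2^nh\|V\|_{C^4}).\end{equation}
Here $X_w$ is the composition of the $n$ critical point maps. The amplitude $A_w$ is supported in $[-1,1]$ and is a product of $n$ factors of modulus $\le\frac12$. By the chain and product rules,
\begin{equation}\label{XW}
|X_w'|\ge(\ep/C)^n,\qquad|X_w^{(j)}|\le(C\ep)^n\ \ (1\le j\le m),\qquad\|A_w\|_{C^{m-1}}=O(1).
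\end{equation}

\subsection{Reading a word from a jet}

Write $D_j\psi(x)=(x,\psi'(x),\dots,\psi^{(j)}(x))$, and use the maximum norm.

\begin{lem}\label{INVERT}
For each letter $a$ and $2\le j\le m$, the jet $D_j\psi(X(y))$ is a function of $D_j(\Gamma_a\psi)(y)$ with Lipschitz constant at most $\ep^{-j-1}$. Here $y$ ranges over $J$, and $\psi$ over the phases whose type differs from that of $a$.
\end{lem}

\begin{proof}
Put $\Theta(z)=(\sigma\ep)^{-1}(\Gamma_a\psi-f_a)'(\sigma z/\ep)$. Its $(j-1)$-jet at $z=\sigma\ep y$, base point included, is a $C\ep^{-j}$-Lipschitz function of $D_j(\Gamma_a\psi)(y)$. By \eqref{DERIV} this jet lies in a compact set, independent of $\ep$, on which $|\Theta'|\ge1/C$. If $e_a=0$, then $\Theta$ is the inverse function of $f_a'-\psi'$. Inversion of jets is $C$-Lipschitz on the compact set, so we get the Lipschitz constant $C\ep^{-j}$.

In general the function in question is the action of $\kappa_a^{-1}$ on $(j-1)$-jets of graphs. With $\ep$ fixed and $\delta\to0$, it converges in $C^1$ to the unperturbed one near the relevant compact set of jets. Its Lipschitz constant is then at most $C\ep^{-j}+1\le\ep^{-j-1}$.
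\end{proof}

\begin{prop}\label{ENTROPY}
Fix $\psi$ of type $0$, a point $y_0\in J$, and all the data of $w$ except the digits. Choose the digits independently and uniformly. For each cube $Q\subset\R^m$ of side $h^2$,
$$\operatorname{Prob}\big((\psi_w'(y_0),\dots,\psi_w^{(m)}(y_0))\in Q\big)=O(h^{-12\beta^2m})\,|Q| .$$
\end{prop}

\begin{proof}
Call the digit $d_j$ of the letter $a_{n+1-t}$ \emph{visible} if $(j+1)t\le\ell$. We claim that, given the invisible digits, at most one word has its jet in $Q$.

Suppose there are two. Let $t$ be the least index for which their letters $a,\tilde a$ in position $n+1-t$ differ. Let $j$ be the largest index of a digit in which $a$ and $\tilde a$ differ; this digit is visible. Apply Lemma \ref{INVERT} to the $t-1$ common final letters. We find points $y,\tilde y$ and phases $\psi_1,\tilde\psi_1$ with
$$|D_j(\Gamma_a\psi_1)(y)-D_j(\Gamma_{\tilde a}\tilde\psi_1)(\tilde y)|\le\ep^{-(j+1)(t-1)}h^2\le\ep^{j+1}.$$
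By \eqref{DERIV}, $|f_a^{(j)}(y)-f_{\tilde a}^{(j)}(y)|\le C\ep^j$. But this difference is a constant of modulus at least $\ep^{j-1}$. This proves the claim.

For $j\ge\beta^{-2}$ exactly $\lfloor\ell/(j+1)\rfloor\le n$ of the digits $d_j$ are visible. Hence the probability is at most $\ep^p$, where
$$p=\sum_{j=\beta^{-2}}^m(j-4)\Big\lfloor\frac\ell{j+1}\Big\rfloor\ge\ell(m-\beta^{-2})(1-5\beta^2)-m^2\ge\ell m(1-6\beta^2)-m^2 .$$
Since $\ep^{\ell m}=h^{2m}=|Q|$, the proposition follows.
\end{proof}

\section{\label{PROOFGAP}Proof of Theorem \ref{GAP}}

We introduce the parameters
$$K=h^{-\beta},\qquad r=h^{2\beta^4}=h^{2/m},\qquad\Delta=h^{\beta^6},\qquad N=m/4 .$$

\begin{prop}\label{CANCEL}
For independent uniformly distributed gates of prescribed alternating types, and for all $v,v_*\in L^2(\R)$ of norm at most $1$,
$$\E\,|\langle T_{G_n}\cdots T_{G_1}v,v_*\rangle|=O\Big(C^n\big(\Delta\,\ecal(v)/h\big)^{1/4}+h^{\beta/5}\Big).$$
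\end{prop}

Apply this to $2^{-n_0}$ times the random vector in Proposition \ref{FLAT}, and use Jensen's inequality and $\Delta h^{s-1}=h^{\beta^6/2}$. This gives Proposition \ref{UPPER} with $n_*=n_0+n$, and hence Theorem \ref{GAP}. It remains to prove Proposition \ref{CANCEL}.

\subsection{The mass of $v_*$ near a curve}

Let $\|V\|_K^2=\|V\|_{L^2}^2+K^{-2}\|V'\|_{L^2}^2$. For an interval $Y$ and a real function $\psi$, put
$$[\psi]_Y=\sup\big\{|\langle e^{i\psi/h}V,v_*\rangle|:V\in H_0^1(Y),\ \|V\|_K\le1\big\}.$$
It is immediate that
\begin{equation}\label{SLOW}|\psi'-\tilde\psi'|\le AKh\ \text{ on }Y\quad\Longrightarrow\quad[\tilde\psi]_Y\le(1+A)[\psi]_Y.\end{equation}
Given $\alpha_0\in[0,1]$, consider the phases of type $0$
$$\psi^l(x)=\alpha_0x^2/2+Khl\,x,\qquad l\in\Z,\quad|Khl|\le9L .$$

\begin{lem}\label{BESSEL}
For every word $w$ we have $\sum_l[\psi_w^l]_J^2=O(h^{-7\beta^2})$.
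\end{lem}

\begin{proof}
If $\psi=\alpha_0x^2/2+\zeta x$, then $\partial_\zeta\psi_w=X_w$. By \eqref{SHORT} and \eqref{XW}, the function $\Phi=(\psi_w^l-\psi_w^{l'})/h$ satisfies $|\Phi'|\ge h^{3\beta^2}K|l-l'|$ and $|\Phi''|\le K|l-l'|$. For $l\ne l'$, one integration by parts gives
$$\Big|\int e^{i\Phi}V_l\overline{V_{l'}}\Big|\le Ch^{-6\beta^2}|l-l'|^{-1}\|V_l\|_K\|V_{l'}\|_K .$$
By Schur's test, $\|\sum_le^{i\psi_w^l/h}V_l\|^2=O(h^{-7\beta^2})\sum_l\|V_l\|_K^2$. The lemma is the dual statement.
\end{proof}

\subsection{A multilinear estimate}

Let $Y=[y_0-r,y_0+r]$. For $\gamma\in\R^m$ let $p_\gamma(y)=\sum_{j=1}^m\gamma_j(y-y_0)^j/j!$.

\begin{lem}\label{MULTI}
Let $V_1,\dots,V_N\in H_0^1(Y)$ satisfy $|V_i|+K^{-1}|V_i'|=O(1)$ and be supported in intervals at mutual distance $\ge\Delta r$. The set of $\gamma\in[-C,C]^m$ such that
\begin{equation}\label{LARGE}|\langle e^{ip_\gamma/h}V_i,v_*\rangle|>\tfrac14K^{-1/4}[p_\gamma]_Y\qquad\text{for all }i\le N\end{equation}
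has Lebesgue measure $O(h^{(\beta/2-\beta^2)N})$.
\end{lem}

\begin{proof}
Put $z=(y-y_0)/r$ and $q_t(z)=\sum_{j=1}^Nt_jz^j$. Fix the $\gamma_j$ with $j>N$, and tile the remaining coordinates by boxes of the form
$$p_\gamma=p+Kh\,q_t(z),\qquad t\in[-1,1]^N.$$
Their sides are small, because $Khr^{-N}=h^{1/2-\beta}$. So it suffices to estimate the proportion of each box on which \eqref{LARGE} holds. By \eqref{SLOW}, $[p_\gamma]_Y\ge cr[p]_Y$ on the box. We may assume $[p]_Y>0$, since otherwise the left side of \eqref{LARGE} vanishes.

By the Riesz representation theorem, $\langle e^{ip/h}V,v_*\rangle=\int_Y(VF_0+K^{-1}V'F_1)\,dy$ for $V\in H_0^1(Y)$, with $\|F_0\|,\|F_1\|\le[p]_Y$. Taking $V=e^{iKq_t}V_i$ and writing $t_0=1$, we get
$$\langle e^{ip_\gamma/h}V_i,v_*\rangle=\sum_{j=0}^Nt_j\int e^{iKq_t(z)}F_{ij}(z)\,dz,\qquad\|F_{ij}\|_{L^2(dz)}=O(r^{-1/2}[p]_Y).$$
The $F_{ij}$ are independent of $t$ and supported where $V_i$ is.

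On the product of the $N$ supporting intervals, the map $(z_i)\mapsto(\sum_iz_i^j)_{1\le j\le N}$ is injective, by Newton's identities. Its Jacobian is a multiple of the Vandermonde determinant and is at least $\Delta^{N^2}$ in modulus. Changing variables and applying Plancherel's theorem in $t$ gives
$$\int_{[-1,1]^N}\prod_{i=1}^N|\langle e^{ip_\gamma/h}V_i,v_*\rangle|^2\,dt=O\big((Kr)^{-N}\Delta^{-N^2}[p]_Y^{2N}\big).$$
By Chebyshev's inequality the proportion is $O\big((K^{-1/2}r^{-3}\Delta^{-N})^N\big)$. Finally, $r^{-3}\Delta^{-N}\le h^{-\beta^2}$.
\end{proof}

\subsection{Wave packet decomposition}

For $z=(x_0,\zeta)\in\R^2$ let
$$g_z(x)=(K^2/\pi)^{1/4}e^{i(\alpha_0x^2/2+\zeta x)/h}e^{-K^2(x-x_0)^2/2},\qquad\tilde v(z)=\langle v,g_z\rangle.$$
For $E\subset\R^2$ put $v_E=\int_E\tilde v(z)g_z\frac{dz}{2\pi h}$. Then $v_{\R^2}=v$ and $\|v_E\|^2\le\int_E|\tilde v|^2\frac{dz}{2\pi h}$.

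The function $g_z\otimes g_z$ is the product of $g_{\sqrt2z}$, in the center of mass variable, with the ground state of $\NN_{\alpha_0,\rho}$, where $\rho=K\sqrt h$. Hence
$$\int|\tilde v|^4\frac{dz}{2\pi h}\le\langle\NN_{\alpha_0,\rho}^{-s}(v\otimes v),v\otimes v\rangle.$$
By Lemma \ref{OSC} we may fix $\alpha_0\in[0,1]$ so that the right side is at most $C\ecal(v)$. The Cauchy--Schwarz inequality then gives, for every measurable $E$,
\begin{equation}\label{SMALLSET}\|v_E\|\le C\big(|E|\,\ecal(v)/h\big)^{1/4}.\end{equation}

The set $E_0=\{|\tilde v|^2>h^{1-\beta^2}\}$ has area at most $2\pi h^{\beta^2}$. Cover $[-2,2]\times[-8L,8L]$ by disjoint \emph{cells} $Q_{l,I}=I\times[Khl,Kh(l+1))$, where $|I|=h^{5\beta^2}$. Outside this rectangle $\|T_ag_z\|=O(h^\infty\langle z\rangle^{-\infty})$, so the remaining wave packets can be ignored. Direct estimation of the integral gives
\begin{equation}\label{CELL}v_{Q_{l,I}\setminus E_0}=(Kh)^{1/2}h^{-\beta^2/2}\,e^{i\psi^l/h}\,W_{l,I}+O(h^\infty).\end{equation}
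Here $W_{l,I}^{(j)}=O(K^j)$, and, since $1/K\ll|I|$, we may take $W_{l,I}$ supported in the concentric interval $3I$. These functions do not depend on the gates.

\subsection{Bad cells}

Let $X_w,A_w$ correspond to the initial phase $\psi^l$. We say that $Q_{l,I}$ is \emph{bad} for $w$ if
$$|\langle e^{i\psi_w^l/h}A_w\cdot W_{l,I}\circ X_w,v_*\rangle|>K^{-1/4}[\psi_w^l]_J .$$
In that case the interval $X_w^{-1}(5I)$ meets $[-1,1]$. By \eqref{SHORT} and \eqref{XW}, its length is at most $5h^{2\beta^2}\le\Delta r$. It therefore lies in the interior of an interval $Y=[y_0-r,y_0+r]$ with $y_0\in r\Z\cap[-2,2]$.

\begin{lem}\label{BAD}
With probability $1-O(h)$ in the gates, the union $E_1$ of the cells which are bad for at least one choice of branches has area $O(C^n\Delta)$.
\end{lem}

\begin{proof}
Condition on the slopes $\alpha$ and signs $\sigma$. Fix the branches, $l$ and $y_0$. We estimate the probability of the following event: there are $N$ bad cells $Q_{l,I_i}$ for which the intervals $X_w^{-1}(5I_i)$ lie in the interior of $Y$ and have mutual distance $\ge\Delta r$.

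Take the Taylor polynomials of $X_w$ and $A_w$ at $y_0$ of degree $D=2\beta^{-3}$, and round their coefficients to precision $K^{-4}$. Since $r^D=K^{-4}$, the resulting polynomials $\tilde X,\tilde A$ are within $O(K^{-4})$ of $X_w,A_w$ in $C^1(Y)$. The pair $(\tilde X,\tilde A)$ belongs to a set, independent of $w$, of cardinality
$$O(K^{12(D+1)})=O(h^{-25\beta^2m}).$$
The functions $V_i=\tilde A\cdot W_{l,I_i}\circ\tilde X$ on $Y$ are supported in $X_w^{-1}(5I_i)$. They satisfy the hypotheses of Lemma \ref{MULTI}, and they differ from $A_w\cdot W_{l,I_i}\circ X_w$ by $O(K^{-3})$ in the norm $\|\cdot\|_K$.

Partition $\R^m$ into cubes of side $h^2$, and let $\gamma$ be any point of the cube containing the jet of $\psi_w^l$ at $y_0$. Since $r^m=h^2$, we have $\psi_w^l-\psi_w^l(y_0)-p_\gamma=O(h^2)$ in $C^1(Y)$. Badness, the inequality $[\psi_w^l]_J\ge[\psi_w^l]_Y$ and \eqref{SLOW} now imply \eqref{LARGE}. Thus the whole cube lies in the exceptional set of Lemma \ref{MULTI} for $V_1,\dots,V_N$.

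That set depends only on $(I_1,\dots,I_N,\tilde X,\tilde A)$. Sum the bound of Proposition \ref{ENTROPY} over the cubes contained in it, and then over those tuples for which Lemma \ref{MULTI} applies. The event has probability
$$O\big(h^{-5\beta^2N}\,h^{-25\beta^2m}\,h^{-12\beta^2m}\,h^{(\beta/2-\beta^2)N}\big)=O\big(h^{\beta m(1/8-39\beta)}\big)=O(h^3).$$
There are $O(h^{-2})$ choices of the branches, $l$ and $y_0$. So with probability $1-O(h)$ none of these events occurs.

In that case, fix the branches and $l$. In each $Y$, a maximal $\Delta r$-separated family of intervals $X_w^{-1}(5I)$ with $Q_{l,I}$ bad has fewer than $N$ members. So all such intervals in $Y$ cover a length at most $5N\Delta r$. Summing over $Y$ and applying $X_w$, the bad intervals $I$ have total length $O((C\ep)^n\Delta)$. There are at most $(C/\ep)^n$ choices of branches, and the heights of the cells sum to $O(1)$ over $l$.
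\end{proof}

\subsection{Proof of Proposition \ref{CANCEL}}

The gates excluded in Lemma \ref{BAD} contribute $O(2^nh)$. For the others, \eqref{SMALLSET} and $\|T_G\|\le2$ bound the contribution of $v_{E_0\cup E_1}$ by $O(C^n(\Delta\ecal(v)/h)^{1/4})$.

The rest of $v$ is a sum of terms \eqref{CELL} over cells which are bad for no choice of branches. Expand $T_{G_n}\cdots T_{G_1}$ into at most $h^{-3\beta^2}$ operators $T_w$ and apply \eqref{WKB}. There are $O(h^{-5\beta^2})$ intervals $I$ and $O(1/(Kh))$ indices $l$, so the remainders sum to $O(h^{1/4})$. By the Cauchy--Schwarz inequality in $l$ and Lemma \ref{BESSEL}, the main terms sum to
$$O(h^{-8\beta^2})\,(Kh)^{1/2}h^{-\beta^2/2}K^{-1/4}\max_w\sum_l[\psi_w^l]_J=O(h^{\beta/4-12\beta^2})=O(h^{\beta/5}).$$
This proves Proposition \ref{CANCEL}, and with it Theorem \ref{GAP}. \qed

\section{\label{RICHSECT}Rich pseudogroups}

A \emph{pseudogroup} on a symplectic surface is a set $\gcal$ of local canonical transformations stable under restriction, composition and inversion. A \emph{chart} is an embedding $\Psi$ of an open disc of $\R^2$ with constant positive Jacobian.

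\begin{defn}
$\gcal$ is \emph{rich} if there is a chart $\Psi$ such that $\Psi^{-1}\gcal\Psi$ contains a map satisfying \eqref{APPROX} for each $\kappa\in\fcal$. The image under $\Psi$ of the open unit disc is then a \emph{rich set}.
\end{defn}

A chart is a canonical transformation composed with a dilation, and the dilation only multiplies $h$ by a constant. So Theorem \ref{GAP} says that if $\gcal$ consists of symmetries of a sequence, then the defect measure vanishes on every rich set.

\begin{proof}[Proof of Corollary \ref{DENSE}]
The restrictions to $B$ of the maps in $\fcal$ extend to compactly supported Hamiltonian diffeomorphisms of $\R^2$. Using small Darboux charts and the density of $\Gamma$, we see that each point of $X$ lies in a rich set. Choose a finite cover by rich sets, and let $S$ be the finite set of elements involved. If the conclusion fails, there are unit vectors $u_k$, with $k\to\infty$, which each $U_k(\kappa)$, $\kappa\in S$, preserves up to a phase and an error $o(1)$. In a Darboux chart the Toeplitz calculus, with its Fourier integral operators, is microlocally unitarily equivalent to the Weyl calculus with $h=1/k$ \cite{BdMG,Ch}. Hence any defect measure of $(u_k)$ vanishes on $X$, although it is a probability measure.
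\end{proof}

\subsection{Rescaling limits}

Let $\Psi_j$ be charts whose domains exhaust $\R^2$. The \emph{limit} $\gcal_\infty$ consists of the local canonical transformations of $\R^2$ which, on each relatively compact open subset of their domain, are $C^\infty$ limits of $\Psi_j^{-1}\kappa_j\Psi_j$ with $\kappa_j\in\gcal$. It is a pseudogroup, and a diagonal argument shows that it is closed under $C^\infty_{loc}$ limits. Since \eqref{APPROX} is an open condition, $\gcal$ is rich whenever $\gcal_\infty$ is.

Let $\mathfrak g(\gcal_\infty)$ be the set of real polynomials whose Hamiltonian flow maps, where defined, all lie in $\gcal_\infty$. By the product formulas for the flows of sums and commutators, it is a Lie algebra under the Poisson bracket. It is invariant under every polynomial automorphism in $\gcal_\infty$.

\begin{lem}\label{LIE}
Suppose that $\mathfrak g=\mathfrak g(\gcal_\infty)$ is infinite dimensional. Suppose also that, at some point $p$, one element of $\mathfrak g$ has non-zero differential, and that $Q_+^2,Q_-^2\in\mathfrak g$ for polynomials $Q_\pm$ which vanish at $p$ with independent differentials. Then $\gcal$ is rich.
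\end{lem}

\begin{proof}
Take a second limit, along the charts $z\mapsto p+z/j$, and let $\mathfrak g'$ be its Lie algebra. It contains the lowest non-constant homogeneous part at $p$ of each element of $\mathfrak g$. So it contains the squares of two independent linear forms, hence all quadratic forms. It contains one non-zero linear form, hence all of them.

Since $\mathfrak g$ is infinite dimensional, some non-zero element has vanishing $2$-jet at $p$. Thus $\mathfrak g'$ contains a non-zero form of degree $\ge3$. Brackets with linear forms produce a non-zero cubic, and irreducibility under $\mathfrak{sl}_2$ gives all cubics. Brackets with $x^2\xi$ then give all powers of $x$. The second limit therefore contains all affine canonical maps and all polynomial shears $(x,\xi)\mapsto(x,\xi+f'(x))$. Hence it contains $\fcal$.
\end{proof}

\subsection{Tangent invariant circles}

A \emph{twist circle} of $T\in\gcal$ is a closed curve near which there are symplectic coordinates $(x,y)\in\R/\Z\times\R$ such that the curve is $\{y=0\}$ and
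\begin{equation}\label{TWIST}T(x,y)=(x+\omega+\tau y,y)+O(y^2),\qquad\tau\ne0 .\end{equation}
The rotation number $\omega$ is \emph{well approximable} if $\liminf_{q\to\infty}q\operatorname{dist}(q\omega,\Z)=0$. Almost every number is well approximable.

\begin{prop}\label{TANGENT}
Let $\ccal,\ccal'$ be twist circles of elements of $\gcal$, and let one of their rotation numbers be well approximable. Suppose that an element of $\gcal$ maps an arc of $\ccal'$ to an arc having a non-degenerate quadratic tangency with $\ccal$. Then $\gcal$ is rich.
\end{prop}

\begin{proof}
Center the coordinates \eqref{TWIST} at the point of tangency and put $x=\rho X$, $y=\rho^2Y$. For bounded $Y$, the lift of $T$ becomes $(X+\omega/\rho+\tau\rho Y,Y)+O(\rho^2)$ in $C^\infty$. The first $O(1/\rho)$ powers of the affine part have bounded derivatives. Hence, for integers $k=O(1/\rho)$ and $l$, a lift of $T^k$ is
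\begin{equation}\label{ITER}(X+a+\tau bY,Y)+O(\rho),\qquad(a,b)=\Big(\frac{k\omega-l}\rho,\,k\rho\Big).\end{equation}

The pairs $(a,b)$ form a lattice of covolume one. Let $\nu(\rho)\le1$ be the maximum norm of its shortest non-zero vector. Then $\log\nu$ is a continuous piecewise linear function of $\log\rho$ with slopes $\pm1$. Where the slope is $+1$, a shortest vector has $|a|\le|b|$. Define $\nu'$ in the same way for $\ccal'$. By hypothesis $\log(\nu\nu')$ is unbounded below as $\rho\to0$. So there are $\rho_j\to0$ with $\nu\nu'\to0$ at which both slopes are $+1$. Passing to a subsequence, and exchanging the circles if necessary, we may assume that $\nu(\rho_j)\to0$.

Take the limit along a further subsequence of these charts. Multiples of the shortest vectors fill out a line on which $b\not\equiv0$. By \eqref{ITER}, $\mathfrak g=\mathfrak g(\gcal_\infty)$ contains $(Y-Y_0)^2$ for some $Y_0$. For $\ccal'$, take a multiple of the shortest vector with $\frac12\le|b|\le1$. In the limit it gives a map $(X'+t'(Y'-Y_0'),Y')$ with $t'\ne0$. The quadratic tangency says that the rescaled coordinates are related in the limit by
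$$X'=\varsigma X,\qquad Y'=\varsigma^{-1}(Y-cX^2),\qquad c\ne0,\ \varsigma\ne0.$$

Use the symplectic coordinates $(X,Z)$, where $Z=Y-cX^2-\varsigma Y_0'$. We have shown that $\gcal_\infty$ contains a shear $(X+t_0Z,Z)$ with $t_0\ne0$, and that $Q_0^2\in\mathfrak g$, where
$$Q_t=Z+e+c(X+tZ)^2$$
and $e$ is a constant. Conjugating, $Q_t^2\in\mathfrak g$ for $t\in t_0\Z$. As $Q_t^2$ is a polynomial in $t$, all its coefficients and all its values lie in $\mathfrak g$. The top two coefficients give $Z^4,XZ^3\in\mathfrak g$. Their brackets give $Z^6,Z^8,\dots$, so $\mathfrak g$ is infinite dimensional.

Choose $p=(X,Z)$ with $|Z|$ large and $-(Z+e)/c=\varrho^2>0$. Define $t_\pm$ by $X+t_\pm Z=\pm\varrho$. Both $Q_{t_\pm}$ vanish at $p$, and there
$$dQ_{t_\pm}=dZ\pm2c\varrho\,(dX+t_\pm dZ),\qquad dQ_{t_+}+dQ_{t_-}=\Big(2-\frac{4(Z+e)}Z\Big)dZ\ne0 .$$
So the two differentials are independent. Also $\partial_XQ_t^2(p)\ne0$ for generic $t$. Lemma \ref{LIE} applies.
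\end{proof}

\section{\label{EIGEN}Billiards and restrictions: Proof of Theorem \ref{STABLE}}

\subsection{Relating eigenfunctions on $M$ to sequences on a curve}

A \emph{section} $\Sigma$ is a relatively compact open set of unit covectors crossing some curve $\ccal$ transversally from one side. Tangential projection identifies it symplectically with an open subset of $T^*\ccal$. Following billiard trajectories of $H$, forwards or backwards, defines local canonical maps between sections. They generate a pseudogroup $\gcal_H$ on the disjoint union of all sections. It contains the Poincar\'e maps of the geodesic flow.

\begin{prop}\label{HOLE}
Let $\phi_h$, $h=\lambda^{-1}\to0$, be normalized eigenfunctions with defect measure $\mu^M$ on $S^*M$. If $\|\phi_h\|_{L^2(H)}\to0$, or if $\|h\partial_\nu\phi_h\|_{L^2(H)}\to0$, then $\mu^M$ vanishes on the geodesic flowout of every rich set of $\gcal_H$.
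\end{prop}

\begin{proof}
In Fermi coordinates along $\ccal$, let $\xi_n$ be the normal momentum. Put $u^\Sigma=\big(\Op(\chi|\xi_n|^{1/2})\phi_h\big)|_\ccal$, where $\chi=1$ near $\overline\Sigma$ and $\xi_n$ has a fixed non-zero sign on $\operatorname{supp}\chi$. There the eigenvalue equation factors into a first order evolution equation in the normal variable. We use three standard consequences (see \cite{GZ,SZ}).

(i) The sequence $u^\Sigma$ is bounded in $L^2(\ccal)$. In a flow box over $\Sigma$, $\mu^M$ is the product of $dt$ and the defect measure of $u^\Sigma$.

(ii) A local Poincar\'e map $\Sigma\to\Sigma'$ of the geodesic flow is quantized by a microlocally unitary Fourier integral operator which takes $u^\Sigma$ to $u^{\Sigma'}+o(1)$ microlocally.

(iii) Let $u^\pm$ correspond to the two lifts of an open subset of $\{|\sigma|<1\}\subset T^*H$. Microlocally on that set, and modulo $o(1)$,
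$$\phi_h|_H=\Op\big((1-\sigma^2)^{-\frac14}\big)(u^++u^-),\qquad hD_\nu\phi_h|_H=\Op\big((1-\sigma^2)^{\frac14}\big)(u^+-u^-).$$

By (iii) and ellipticity, the hypothesis gives $u^+=-u^-+o(1)$ in the first case and $u^+=u^-+o(1)$ in the second. Thus the reflections also have property (ii). Every element of $\gcal_H$ from $\Sigma$ to itself is therefore a symmetry of $u^\Sigma$. Now apply Theorem \ref{GAP} and (i).
\end{proof}

In negative curvature $\mu^M$ charges every non-empty open set \cite{DJN}. If $H$ were not uniformly good, a subsequence of eigenfunctions would satisfy the hypothesis of Proposition \ref{HOLE}. So Theorem \ref{STABLE} follows from the next statement.

\begin{prop}
If $(M,g)$ has negative curvature and $H$ has a stable periodic billiard trajectory, then $\gcal_H$ is rich.
\end{prop}

\begin{proof}
Let $T\in\gcal_H$ be the Poincar\'e map of the trajectory on a section $\Sigma$. Choose coordinates $z$ in which its fixed point is $0$ and $DT(0)$ is a rotation. We use the KAM theorem with Whitney smooth dependence on the rotation number \cite{Po,La,Sh}, in the following form. For small $r$ there is a smooth function $I$ on $\{r\le|z|\le2r\}$, with $I(rz)$ as close to $|z|^2$ in $C^2$ as we wish, and a set $\kcal\subset(2,3)$ of positive measure such that $\{I=c\}$ is a twist circle of $T$ for $c\in\kcal$. The rotation number is a bi-Lipschitz function of $c\in\kcal$. After removing a null set, all these rotation numbers are well approximable.

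The weak stable and unstable foliations of the geodesic flow $G^t$ cut $\Sigma$ in two transverse $C^1$ foliations \cite{HP}, with uniformly smooth leaves. For small $r$, the function $I$ is strictly convex along the leaves. On one side of $0$, each $c\in(2,3)$ is therefore the non-degenerate minimum of $I$ on a unique local unstable leaf, attained at a point $z(c)$, and $c$ is a $C^1$ parameter for these leaves.

By ergodicity almost every point has a dense backward orbit, and this property depends only on the weak unstable leaf. We may thus fix a Lebesgue density point $c_0$ of $\kcal$ such that $z_0=z(c_0)$ has a dense backward orbit. Fix also $z'\in\{I=c_0\}$ at which this circle is transverse to the stable leaf. Choose $t_j\to\infty$ with $z_j=G^{-t_j}z_0\in\Sigma$ and $z_j\to z'$. Let $\kappa_j$ be the Poincar\'e map along the orbit from $z_j$ to $z_0$, and let $\Lambda_j\to\infty$ be its unstable expansion factor.

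We apply the inclination lemma and bounded distortion \cite{KH}. There are a small interval $J'$ around $c_0$ and a segment $W$ of the unstable leaf around $z_0$, both independent of $j$, with the following properties. For $c\in J'$, the circle $\{I=c\}$ crosses the local stable leaf of $z_j$. The map $\kappa_j$ takes a short arc around the crossing onto a graph over $W$, stretching it by a factor comparable to $\Lambda_j$. Uniformly in $c$, these graphs are at distance $O(\Lambda_j^{-1})$ from $W$ and tend to $W$ in $C^2$.

So $I$ has a non-degenerate minimum $F_j(c)=c_0+O(\Lambda_j^{-1})$ on each graph. At the minimum, $dI=F_j'(c)\,d(I\circ\kappa_j^{-1})$. Since $\kappa_j$ preserves area, $|d(I\circ\kappa_j^{-1})|$ is comparable to the stretching factor. Hence $|F_j'|$ is comparable to $\Lambda_j^{-1}$. It follows that $F_j(\kcal\cap J')$ fills a fixed positive proportion of an interval centered at $c_0$ of length $O(\Lambda_j^{-1})$. As $c_0$ is a density point, this set meets $\kcal$ for large $j$. This gives a quadratic tangency as in Proposition \ref{TANGENT}.
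\end{proof}

\section{\label{EX}Examples of uniformly good curves}

\subsection{Generic curves: Proof of Theorem \ref{GENERIC}}

Stable periodic trajectories persist under perturbation. By Theorem \ref{STABLE} it suffices to create one by an arbitrarily small perturbation of $H$.

Consider a periodic trajectory with a vertex at which it is reflected exactly once, at an angle $\theta$ to $H$. Let $x$ be arclength on $H$ from the vertex and $\sigma$ the tangential momentum. Displace $H$ normally by $tx^j$ near the vertex, where $j\ge2$. The trajectory is unchanged, and the length function changes by $\pm2t\sin\theta\,x^j$ plus terms of higher order. So the Poincar\'e map is composed with
\begin{equation}\label{KICK}(x,\sigma)\mapsto(x,\sigma\pm2jt\sin\theta\,x^{j-1})\end{equation}
modulo terms of order $j$.

Suppose that the trace of the Poincar\'e map lies in $(1,2)$. Then it is elliptic with no resonance of order $\le4$. Taking $j=4$ changes the first Birkhoff coefficient by a non-zero multiple of $t$, because $x^4$ has positive mean on the invariant ellipses of the linear part. It is therefore enough to produce a trajectory, with such a vertex, whose trace lies in $(1,2)$. There are two cases.

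\smallskip\noindent\emph{Case 1: $|k_H|<k_0$ at some point.} After a small perturbation, $0<k:=|k_H(q)|<k_0$ at an interior point $q$. Let $\xi$ arrive at $q$ on the focusing side at angle $\theta$, and let $\xi'$ be its reflection. The unstable horocycle of $\xi$ and the stable horocycle of $\xi'$ have bounded curvatures $U^+,U^-\ge k_0$, which are continuous in $\theta$. Hence $U^++U^--2k/\sin\theta$ is positive at $\theta=\pi/2$ and negative for small $\theta$. Fix $\theta$ at which it vanishes.

There are arbitrarily long geodesic loops at $q$ whose initial and final directions tend to $\xi'$ and $\xi$. Indeed, mixing gives long segments with nearly these end vectors, and in negative curvature moving their endpoints to $q$ changes the end directions only slightly. Turn $H$ slightly at $q$ so that such a loop obeys the law of reflection.

Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the Jacobi matrix of the loop. By the mirror equation, the trace of the resulting periodic trajectory is
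$$\pm b\Big(\frac db+\frac ab-\frac{2k}{\sin\theta}\Big).$$
The ratios $d/b$ and $a/b$ are curvatures of large geodesic circles. They tend to $U^+$ and $U^-$, while $b\to\infty$. So a change of $k$ which tends to zero makes the trace equal to $3/2$.

\smallskip\noindent\emph{Case 2: $H$ is closed and $k_H$ never vanishes.} Short chords of $H$ define an area preserving billiard map for small $\theta$. By the interpolating Hamiltonian of Melrose and Marvizi--Melrose \cite{Me,MM}, there are coordinates $(X,Y)\in\R/\Z\times[0,Y_0)$, smooth in $(x,\theta)$ up to $\{\theta=0\}=\{Y=0\}$, in which this map is $(X+Y,Y)+O(Y^\infty)$.

For a large integer $q$, its $q$th iterate near $Y=1/q$ is $(X+qY,Y)+O(q^{-\infty})$. The points at which $X$ advances by exactly $1$ form a graph over the circle, and by area preservation this graph meets its image. We obtain a periodic trajectory with $q$ vertices, spaced at distances comparable to $1/q$. Its trace is $2+O(q^{-\infty})$, and the entry $\partial x/\partial\theta$ of its linearized Poincar\'e map is comparable to $q$. By \eqref{KICK} with $j=2$, some $t=O(q^{-\infty})$ moves the trace into $(1,2)$. Cut off the displacement at a distance of order $1/q$, so that the other vertices are unaffected. It tends to zero in $C^\infty$ as $q\to\infty$. \qed

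\subsection{Pairs of circles: Proof of Theorem \ref{ANY}}

Let $H_0\subset\R^2$ be the union of two Euclidean circles of radii $R,R'$ and centers $(0,0)$, $(d,0)$, where $0<d<R+R'$. Parametrize oriented lines by $x_1\cos\vartheta+x_2\sin\vartheta=p$. The billiard map of the first circle is
$$(\vartheta,p)\mapsto(\vartheta+2\arccos(p/R),\,p),$$
so each curve $\{p=c\}$ with $|c|<R$ is a twist circle. Likewise $\{p=c'+d\cos\vartheta\}$, $|c'|<R'$, is a twist circle for the second billiard map. When $c'=c-d$ the two are quadratically tangent at $\vartheta=0$. This happens for an interval of values of $c$, so we can make the first rotation number well approximable. By Proposition \ref{TANGENT}, $\gcal_{H_0}$ is rich. No Diophantine condition on $R,R',d$ is involved.

Let $(q,\xi)\in S^*M$ with $q\in\Omega$. Place $H_0$ in $T_qM$ so that the line through $0$ in the direction $\xi$ belongs to a rich set, and consider the curve $\exp_q(\rho H_0)$. Richness involves finitely many billiard maps on compact sets, so it persists under small perturbations of the metric and the curve. As $\rho\to0$ the rescaled metric tends to the Euclidean one. Thus for small $\rho$ the curve lies in $\Omega$ and has a rich set which the geodesic through $(q,\xi)$ meets.

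By the assumption on $\Omega$, the flowouts of these rich sets form an open cover of $S^*M$. Take a finite subcover, and let $H$ be the union of the corresponding curves. By compactness, for $(g',H')$ close to $(g,H)$ the flowouts of the rich sets still cover the unit cosphere bundle. If $H'$ were not uniformly good, Proposition \ref{HOLE} would produce a probability measure which vanishes identically. \qed

\end{document}
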